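\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}

\title[Gibbs measures for the Skyrme model]{Invariance and ergodicity of Gibbs measures for the $(3+1)$ Skyrme model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
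We study hedgehog fields of the $(3+1)$-dimensional Skyrme model in thermal equilibrium. In every topological degree and at every temperature we construct the Gibbs measure and an almost surely global flow preserving it. We prove that this flow has the Kolmogorov property, so it is ergodic and mixing of all orders.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the statistical mechanics of the Skyrme model \cite{Sk}, in which baryons are topological solitons of an $SU(2)$-valued pion field on $\R^{3+1}$. A hedgehog field has the form $\cos f-i(\sigma\cdot\mathbf n)\sin f$. Here $\sigma$ is the vector of Pauli matrices, $\mathbf n$ is the radial unit vector, and $f=f(t,r)$. Put
\[
a(r,y)=(r^2+2\sin^2y)^{\frac12},\qquad P(r,y)=\sin^2y+\frac{\sin^4y}{2r^2}.
\]
In suitable units the equation of motion is
\begin{equation}\label{sk}
a(r,f)^2(f_{tt}-f_{rr})-2rf_r+\sin(2f)(f_t^2-f_r^2)+\sin(2f)\Bigl(1+\frac{\sin^2f}{r^2}\Bigr)=0.
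\end{equation}
The degree $n\in\mathbb Z$ is fixed by the conditions $f(t,0)=n\pi$ and $f(t,\infty)=0$. The energy is
\begin{equation}\label{energy}
E=\int_0^\infty\Bigl(\frac12a(r,f)^2(f_t^2+f_r^2)+P(r,f)\Bigr)dr.
\end{equation}

Solutions of finite energy are by now well understood. Li \cite{Li} proved that large smooth data give global solutions. Jeong \cite{Je} recently proved that every finite energy solution scatters to the unique static solution $Q_n$ of its degree, the Skyrmion. We consider instead a field at temperature $1/\beta>0$, with data sampled from the formal Gibbs measure
\begin{equation}\label{formal}
Z^{-1}e^{-\beta E}\prod_{r>0}df(r)\,dp(r),\qquad p=a(r,f)^2f_t.
\end{equation}
Such a field has infinite energy and is no smoother than a Brownian path, so the products in \eqref{sk} are undefined. The first problem is therefore to construct \eqref{formal} and its dynamics. The second is the ergodic problem: does this Hamiltonian evolution, with no added friction or noise, bring the field back to equilibrium?

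We solve both problems for all $n$ and $\beta$. Informally, the classical flow extends to almost every sample of \eqref{formal} without renormalization, preserves the measure, and is mixing in a strong sense. Section \ref{sec:main} contains the precise statements.

\medskip
\noindent\textbf{Main steps of the proof}

\medskip
\noindent Step $1$. Removal of the derivative terms and construction of the measure.

We start from the key idea of \cite{Li}, which is to replace $f$ by $v=\int_0^fa(r,y)\,dy$. This removes all derivatives from the nonlinearity. The map $(f,p)\mapsto(v,v_t)$ also preserves area for each $r$, and it turns \eqref{formal} into a perturbation of a Gaussian measure. The perturbation is focusing. It is integrable at every temperature because the five-dimensional Hardy constant $\frac94$ is larger than $2$.

\medskip
\noindent Step $2$. The global flow.

At Brownian regularity the new equation is subcritical near $r=0$. We prove invariance for a regularized equation and use it to obtain uniform bounds. The limit is the unique solution in a weighted space of continuous functions.

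\medskip
\noindent Step $3$. Reduction to two light cones.

By a theorem of Rokhlin and Sinai, it suffices to show that an observable $F$ is constant if it can be read off both from the future cone $\{t\ge r\}$ and from the past cone $\{t\le-r\}$. Such an $F$ is unaffected by variations of the solution which vanish in one of the two cones. We show that, among variations supported in $r\ge R$, these span the kernel of a single one-form $\theta$. Thus $dF\wedge\theta=0$.

\medskip
\noindent Step $4$. Non-integrability.

For the free wave equation $\theta$ is closed. For the Skyrme equation we compute $\theta\wedge d\theta$ at a large spatial scale. The cubic part of the nonlinearity produces a nondegenerate Gaussian variable as the leading term. Hence $\theta\wedge d\theta\ne0$ almost surely, which forces $dF=0$.

\medskip
\noindent\textbf{Connection with other works}.

\begin{enumerate}
\item The change of unknown and formula \eqref{q} below are due to Li \cite{Li}, who also saw the role of Hardy's inequality. The same potential governs the linear stability of the Skyrmion \cite{CDSS}. Jeong \cite{Je} simplified the transformation and used the quadratic and cubic bounds on the nonlinearity which we also need. Defining rough solutions by a change of unknown is familiar from the Cole--Hopf solution of the KPZ equation \cite{BG}.

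\item Gibbs measures for Hamiltonian PDE were developed in \cite{LRS,MV,Bo}. The use of invariance as a substitute for a conservation law is due to Bourgain \cite{Bo}. Xu \cite{Xu} treated a radial semilinear wave equation on $\R^3$, and \cite{BJ,BLS} treat Brownian wave maps in $1+1$ dimensions. The closest earlier work is that of Bringmann \cite{Br}. He constructed invariant Gibbs measures in every degree for equivariant wave maps outside a ball, a semilinear substitute for the Skyrme model, and deduced that soliton resolution fails for random data. We know of no earlier construction for the Skyrme model itself.

\item McKean and Vaninsky \cite{MV} raised the ergodic problem for nonlinear wave equations on the line. McKean \cite{Mc} solved it for the sinh-Gordon equation. Zhang and Liu \cite{ZL} recently proved mixing for KdV with white noise data by an argument of Hopf type. Both equations are completely integrable. Jak\v si\'c and Pillet \cite{JP} proved return to equilibrium for finitely many nonlinear degrees of freedom coupled to a linear field. Our argument uses no integrable structure, and our field is nonlinear at every radius. We do use that the nonlinearity weakens as $r\to\infty$, and we make no claim about translation invariant equations or about a nonzero pion mass.

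\item Steps 3 and 4 adapt Hopf's argument \cite{Ho} and the accessibility method of Brin and Pesin \cite{BP}. The form $\theta$ comes from the non-radiative wave $1/r$, which is also the obstruction in the exterior energy estimates of \cite{KLS}.
\end{enumerate}

\section{Reformulation and main results}\label{sec:main}

Fix $n\in\mathbb Z$ and $\beta>0$. Define
\[
\Psi(r,z)=\int_0^za(r,y)\,dy,\qquad W(r,\Psi(r,z))=P(r,z)+\int_0^z(a\Psi_{rr})(r,y)\,dy.
\]
For each $r>0$ the map $\Psi(r,\cdot)$ is a diffeomorphism of $\R$. Let $v_n(r)$ be the product of $\Psi(r,n\pi)$ and a smooth cutoff which equals $1$ for $r\le1$ and $0$ for $r\ge2$. Our unknown is
\begin{equation}\label{u}
u=\Psi(r,f)-v_n(r).
\end{equation}
Set
\[
M(r,u)=W(r,v_n+u)-W(r,v_n)-v_n''u-\frac{u^2}{r^2},\qquad N=\partial_uM,\qquad q=\partial_uN.
\]
We use the weights
\[
\rho(r)=\max\{r^{\frac25},r^{\frac35}\},\qquad \omega(r)=\min\{r^{-\frac65},r^{-\frac{11}5}\}.
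\]
The following lemma is proved in Appendix \ref{app:A}.

\begin{lem}\label{lem:N}
A smooth function $f$ solves \eqref{sk} if and only if
\begin{equation}\label{eq}
Lu+N(r,u)=0,\qquad L=\partial_t^2-\partial_r^2+\frac2{r^2}.
\end{equation}
With $A=1+2r^{-2}\sin^2f$ we have
\begin{gather}
q=-\tfrac12(A-1)(3+A^{-2}),\qquad |q|\le4r^{-2},\label{q}\\
|N|\le C(1+|u|/\rho)^3\omega,\qquad |q|\le C(1+|u|/\rho)^2\omega/\rho,\label{Nbound}\\
M\ge-r^{-2}u^2-C(1+|u|)\mathbf 1_{[1,2]}(r).\label{Mbound}
\end{gather}
Moreover, for every $R>0$ and $k\ge0$,
\begin{equation}\label{far}
|\partial_u^kq|\le C_{k,R}\,r^{-2-k}\quad(r\ge R),\qquad \partial_uq=-8ur^{-4}+O(|u|^3r^{-6})\quad(r\ge2).
\end{equation}
\end{lem}

We next describe the phase space. Let $\Omega$ consist of the functions $B:\R\to\R$ with $B(0)=0$ which are locally H\"older continuous of every order below $\frac12$ and satisfy $B(s)=o(|s|^{3/5})$ at infinity. Each $B\in\Omega$ gives a solution of $L\ell=0$, namely
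\begin{equation}\label{free}
\ell(t,r)=B(t+r)+B(t-r)-\frac1r\int_{t-r}^{t+r}B(s)\,ds.
\end{equation}
Write $B_\pm(r)=B(r)\pm B(-r)$. The Cauchy data $x=(x_0,x_1)$ of $\ell$ satisfy, as distributions on $(0,\infty)$,
\begin{equation}\label{data}
x_0'+x_0/r=B_+',\qquad x_1=B_-'-B_-/r.
\end{equation}
They determine $B\in\Omega$. We identify $B$ with $x$ and write $\ell=\ell_x$. The free evolution $S_t$ is then the shift $B\mapsto B(\cdot+t)-B(t)$.

By \eqref{data} and integration by parts,
\[
\|x\|_{\cH}^2:=\int_0^\infty\Bigl((x_0')^2+\frac{2x_0^2}{r^2}+x_1^2\Bigr)dr=2\int_\R(B')^2ds.
\]
Solving \eqref{data} for test functions $x$ shows that $\{B'\in L^2\}$ corresponds exactly to the completion $\cH$ of $C_c^\infty(0,\infty)^2$ in this norm. Thus $\cH\subset\Omega$.

Let $\gamma$ be the law on $\Omega$ of two-sided Brownian motion with variance $|s|/(2\beta)$. It is invariant under $S_t$. Its Cameron--Martin space is $\cH$, with norm $\sqrt\beta\|\cdot\|_{\cH}$. In particular $x_1$ is a white noise independent of $x_0$.

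\medskip
\noindent\textbf{Notation}. We put $\|h\|_\rho=\sup_{r>0}|h|/\rho$ and $\|u\|_T=\sup_{|t|\le T}\|u(t)\|_\rho$. The symbol $\E$ denotes expectation under $\gamma$. We refer to \cite{Bog} for standard facts on Gaussian measures.

\medskip
For $x\in\Omega$, formula \eqref{free} shows that $\|\ell_x\|_T<\infty$ for all $T$, and that $x_0/\rho\to0$ at $0$ and at $\infty$. By \eqref{Nbound} the integral
\[
\cM(x)=\int_0^\infty M(r,x_0(r))\,dr
\]
converges absolutely. If $x=(u,u_t)\in\cH$, then (see Appendix \ref{app:A})
\begin{equation}\label{Eid}
E=\tfrac12\|x\|_{\cH}^2+\cM(x)+c_n,
\end{equation}
where $c_n$ is a constant. Also $dp=a\,du_t$ for fixed $f$, and $df=a^{-1}du$. So the meaning of \eqref{formal} is
\begin{equation}\label{mu}
d\mu=d\mu_{n,\beta}=Z^{-1}e^{-\beta\cM}\,d\gamma.
\end{equation}

\begin{defn}
A \emph{solution} is a continuous function $u$ on $\R\times(0,\infty)$ which satisfies \eqref{eq} in distributions and has $\|u\|_T<\infty$ for all $T$. Solutions on $[-T,T]$ are defined in the same way.
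\end{defn}

By the equation, a solution is $C^2$ in time with values in distributions, so it has Cauchy data. The function $f$ given by \eqref{u} is continuous and has degree $n$ at all times.

\begin{thm}[Gibbs measure and global flow]\label{thm1}
Let $n\in\mathbb Z$ and $\beta>0$.
\begin{enumerate}
\item Formula \eqref{mu} defines a probability measure equivalent to $\gamma$.
\item For $\mu$-almost every $x$ there is a unique solution $u_x$ with data $x$. Its law $\mathbb P$ on $C(\R\times(0,\infty))$ is invariant under the translations $\tau_su=u(\cdot+s,\cdot)$.
\item For these $x$ there are $x^j\in\Omega$ which are data of smooth global solutions $f_j$ of \eqref{sk} and satisfy $\|\ell_{x^j}-\ell_x\|_T\to0$ for all $T$. For any such sequence, $f_j\to f$ locally uniformly.
\end{enumerate}
\end{thm}

Thus the map $\Phi_t$ which sends $x$ to the data of $u_x$ at time $t$ is a $\mu$-preserving flow, isomorphic to $(\tau_t,\mathbb P)$. By (3) it is the continuous extension of the classical Skyrme flow. The main result is the following.

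\begin{thm}[Kolmogorov property]\label{thm2}
For every $n\in\mathbb Z$, $\beta>0$ and $t\ne0$, the map $\Phi_t$ is a Kolmogorov automorphism of $(\Omega,\mu_{n,\beta})$. In particular the flow is ergodic and mixing of all orders.
\end{thm}

\begin{cor}\label{cor}
Let $I\subset(0,\infty)$ be a compact interval and let $\varepsilon>0$.
\begin{enumerate}
\item If $\nu\ll\mu$ is a probability measure, then $\nu(\Phi_t^{-1}Y)\to\mu(Y)$ as $|t|\to\infty$ for every Borel set $Y$. This applies to the law of $x+h$, where $x$ has law $\mu$ and $h\in\cH$ is arbitrarily large.
\item Let $f_*\in C(I)$. Almost surely, the proportion of times $t\in[0,T]$ with $\sup_I|f(t)-f_*|<\varepsilon$ converges as $T\to\infty$ to a positive deterministic limit.
\item For $f_*=Q_n$ and large $\beta$ this limit is at least $1-e^{-c\beta}$, with $c=c(n,I,\varepsilon)>0$.
\end{enumerate}
\end{cor}

So a cold field stays near the Skyrmion most of the time, yet it keeps returning near every other profile.

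\section{Construction of the Gibbs measure}

Part (1) of Theorem \ref{thm1} follows from the next estimate. Write $M_-=\max\{-M,0\}$.

\begin{prop}\label{prop:Z}
For $1\le p<\frac98$ we have
\begin{equation}\label{Z}
\E\exp\Bigl(p\beta\int_0^\infty M_-(r,x_0)\,dr\Bigr)<\infty.
\end{equation}
For $\beta\ge1$ the left side is at most $e^{C\beta}$, with $C=C(n,p)$.
\end{prop}

\begin{proof}
Put $\cN(x)=\|r^{-1}(|x_0|-\rho)_+\|_{L^2(dr)}$, which is finite on $\Omega$. Fix $\varepsilon>0$ and a large $K$. Where $|x_0|\le K\rho$, \eqref{Nbound} gives $|M|\le C_K\rho\omega$, and $\rho\omega$ is integrable. Where $|x_0|>K\rho$, \eqref{Mbound} gives $M_-\le(1+\varepsilon)r^{-2}(|x_0|-\rho)^2$ if $K$ is large enough. Hence
\begin{equation}\label{MN}
\int_0^\infty M_-(r,x_0)\,dr\le(1+\varepsilon)\cN(x)^2+C_\varepsilon.
\end{equation}
Hardy's inequality $\int r^{-2}h_0^2\le4\int(h_0')^2$ gives $\|h_0/r\|_{L^2}\le\frac23\|h\|_{\cH}$. Therefore
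\[
|\cN(x+h)-\cN(x)|\le\tfrac23\|h\|_{\cH}.
\]
If $m$ is a median of $\cN$, Gaussian concentration yields $\gamma(\cN>m+s)\le e^{-9\beta s^2/8}$. Choosing $p(1+\varepsilon)<\frac98$ proves \eqref{Z}. The last assertion follows because $m$ can be taken nonincreasing in $\beta$.
\end{proof}

\section{Global flow and invariance}

The Riemann function of $L$ is
\[
\cR(t,r;t',r')=\frac{r^2+r'^2-(t-t')^2}{2rr'}.
\]
It is annihilated by $L$ and equals $1$ when $|t-t'|=|r-r'|$. Taking $B(s)=-\frac s2\int_{|s|}^\infty h(r')\,dr'/r'$ in \eqref{free}, we find
\begin{equation}\label{vel}
\ell_{(0,h)}(t,r)=\frac12\int_{|r-t|}^{r+t}\cR(t,r;0,r')h(r')\,dr',\qquad t\ge0.
\end{equation}
Hence the solution of $Lw=g$ with zero data is
\[
\cD g(t,r)=\frac12\int_0^t\int_{|r-(t-t')|}^{r+(t-t')}\cR\,g(t',r')\,dr'dt'
\]
for $t\ge0$, with the reflected formula for $t\le0$. On the domain of integration $|\cR|\le1$.

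\begin{lem}\label{lem:D}
If $|g(t,r)|\le G(t)\omega(r)$, then $\|\cD g(t)\|_\rho\le C|\int_0^tG^3|^{1/3}$. The functions $\cD g$ with $|g|\le\omega$ are equicontinuous on compact subsets of $\{r>0\}$.
\end{lem}

\begin{proof}
For fixed $r'$, the variable $t'$ ranges over an interval of length at most $2\min\{r,r'\}$. Apply H\"older's inequality in $t'$. Then use $\min\{r,r'\}^{2/3}\le r^{2/5}r'^{4/15}$ and $\int\omega(r')r'^{4/15}dr'<\infty$. The same bound shows that very small and very large $r'$ contribute uniformly little. On the remaining range the kernel depends continuously in $L^1$ on $(t,r)$.
\end{proof}

\begin{lem}\label{lem:uniq}
Let $u,\tilde u$ be solutions with data $x,\tilde x\in\Omega$.
\begin{enumerate}
\item We have $u=\ell_x-\cD N(u)$.
\item If $x=\tilde x$, then $u=\tilde u$. For fixed $u$, we have $\|\tilde u-u\|_T\to0$ as $\|\ell_{\tilde x}-\ell_x\|_T\to0$.
\item If $x=\tilde x$ on $(0,R)$ and $u=\tilde u$ on the ray $\{r=R+t,\ t\ge0\}$, then $u=\tilde u$ in the cone $\{t\ge r\}$. The time reversed statement also holds.
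\end{enumerate}
Parts (1) and (2) also hold for solutions on $[-T,T]$.
\end{lem}

\begin{proof}
Suppose that $w$ is locally bounded up to $r=0$, vanishes for $t<0$, and solves $Lw=0$ in $r>0$. We claim that $w=0$. If $\psi$ is a radial test function on $\R^{1+5}$, then $L(r^2\psi)=r^2\square_5\psi$. Cutting $r^2\psi$ off at $r\sim\varepsilon$ creates a bounded error on a set of measure $O(\varepsilon)$. So $r^{-2}w$ solves the wave equation in distributions on all of $\R^{1+5}$, and the claim follows. Applying it to $\mathbf 1_{t>0}(u-\ell_x+\cD N(u))$, and to the analogous function for $t<0$, gives (1).

Let $e(t)=\|\tilde u(t)-u(t)\|_\rho$. By (1), \eqref{Nbound} and Lemma \ref{lem:D},
\[
e(t)^3\le C\|\ell_{\tilde x}-\ell_x\|_T^3+C\Bigl|\int_0^t(1+e)^6e^3\Bigr|,
\]
with $C$ depending only on $\|u\|_T$. Comparison with the corresponding ODE gives (2).

For (3), note that $\ell_x=\ell_{\tilde x}$ in the triangle $|t|+r\le R$. The same estimate, restricted to this triangle, gives $u=\tilde u$ there. Thus $u-\tilde u$ vanishes on the two null sides of the quadrant $\{t>|r-R|\}$. Let $d$ be its product with the indicator of that quadrant.

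In null coordinates $\xi,\eta$, a continuous function solves $\partial_\xi\partial_\eta d=g$ exactly when its second difference over each rectangle equals the integral of $g$. This property survives the truncation. Hence $Ld$ is the truncation of $N(\tilde u)-N(u)$, and $|Ld|\le C_T\|d(t)\|_\rho\,\omega$ for $t\le T$. The claim gives $d=\cD Ld$. Lemma \ref{lem:D} and Gronwall's inequality give $d=0$.
\end{proof}

We now regularize the equation. Let $M_j(r,u)=\zeta_j(r)\zeta(u/j)M(r,u)$. Here $\zeta_j\in C_c^\infty(0,\infty)$ equals $1$ on $[1/j,j]$, the function $\zeta\in C_c^\infty(\R)$ equals $1$ near $0$, and both take values in $[0,1]$. Let $J_j$ be convolution in $r$ with an even mollifier whose width is at most $1/j$ times the distance from $\operatorname{supp}\zeta_j$ to $0$, where $j\ge4$. Put
\[
\cM_j(x)=\int M_j(r,J_jx_0)\,dr,\qquad Y_j(x)=-J_j\bigl[\partial_uM_j(\cdot,J_jx_0)\bigr],
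\]
and $d\mu_j=Z_j^{-1}e^{-\beta\cM_j}d\gamma$.

If $J_j$ is omitted, then $e^{-\beta\cM_j}\to e^{-\beta\cM}$ in $L^{10/9}(\gamma)$ by \eqref{Z} and dominated convergence. Each $M_j$ is bounded with compact support, so this remains true with $J_j$ if the widths are small enough. We fix such widths. Then $\mu_j\to\mu$ in total variation. By \eqref{Nbound}, uniformly in $j$,
\begin{equation}\label{Yj}
|Y_j(x)|\le C(1+\|x_0\|_\rho)^3\omega.
\end{equation}

For fixed $j$, the map $Y_j$ is bounded into $L^2$ and Lipschitz with respect to the supremum of $x_0$ on a compact interval. Picard iteration therefore solves
\[
\Phi^j_tx=S_tx+\int_0^tS_{t-t'}\bigl(0,Y_j(\Phi^j_{t'}x)\bigr)dt'
\]
globally, with the integral in $\cH$. This defines a flow on $\Omega$, and
\begin{equation}\label{Lip}
\|\Phi_t^j(x+h)-\Phi_t^jx\|_{\cH}\le e^{C_j|t|}\|h\|_{\cH}.
\end{equation}

\begin{lem}\label{lem:inv}
The flow $\Phi^j_t$ preserves $\mu_j$.
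\end{lem}

\begin{proof}
Put $K_sx=x+s(0,Y_j(x))$ and $D(x)=\langle Y_j(x),x_1\rangle$. Under $\mu_j$ the component $x_1$ is still a white noise independent of $x_0$. By the Cameron--Martin formula, the density of $(K_s)_*\mu_j$ with respect to $\mu_j$ is
\[
\exp\bigl(\beta sD-\tfrac12\beta s^2\|Y_j\|_{L^2}^2\bigr).
\]
Since $\frac d{dt}\cM_j(S_tx)=-D(S_tx)$, the density of $(S_{-s})_*\mu_j$ is
\[
\exp\bigl(\beta\cM_j-\beta\cM_j\circ S_s\bigr)=\exp\Bigl(\beta\int_0^sD\circ S_t\,dt\Bigr).
\]
The last exponent is bounded, and $t\mapsto D\circ S_t$ is continuous in $L^2(\gamma)$. So both densities equal $1+\beta sD+o(s)$ in $L^1(\mu_j)$. It follows that $(S_sK_s)_*\mu_j-\mu_j$ has total variation $o(s)$.

By the integral equation, $s^{-1}\|\Phi^j_sx-S_sK_sx\|_{\cH}$ is bounded and tends to $0$ for each $x$. Let $G$ be a bounded Borel function which is Lipschitz along $\cH$. Then
\[
\Bigl|\int(G\circ\Phi_s^j-G)\,d\mu_j\Bigr|\le o(s)\bigl(\|G\|_\infty+\operatorname{Lip}_{\cH}G\bigr),
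\]
where $o(s)$ does not depend on $G$. Take $s=t/m$, apply this to $G\circ\Phi^j_{ks}$ for $0\le k<m$ using \eqref{Lip}, sum, and let $m\to\infty$. We get $\int G\circ\Phi^j_t\,d\mu_j=\int G\,d\mu_j$. Such functions $G$ determine the measure.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}, parts (2) and (3)]
Let $u^j(t)$ be the first component of $\Phi_t^jx$, so that $u^j=\ell_x+\cD Y_j(u^j)$. By \eqref{Yj} and Lemma \ref{lem:D},
\[
\|u^j\|_T\le\|\ell_x\|_T+C\Bigl(\int_{-T}^T(1+\|u^j(t)\|_\rho)^9dt\Bigr)^{\frac13}.
\]
By Lemma \ref{lem:inv}, H\"older's inequality and Fernique's theorem, the integral has $\mu_j$-expectation at most $CT$. Therefore
\begin{equation}\label{tight}
\lim_{K\to\infty}\limsup_{j\to\infty}\mu(\|u^j\|_T>K)=0.
\end{equation}
By Fatou's lemma, the Borel set $\Omega_0$ on which $\liminf_j\|u^j\|_T<\infty$ for every integer $T$ has full measure.

Let $x\in\Omega_0$, and take a subsequence along which $\|u^j\|_T$ is bounded. It is locally equicontinuous by Lemma \ref{lem:D}. By dominated convergence, each limit point solves $u=\ell_x-\cD N(u)$ on $[-T,T]$. By uniqueness we obtain a global solution $u_x$, and every such subsequence converges to it on $[-T,T]$. This shows that $u_x$ is Borel in $x$. With \eqref{tight} it also shows that $u^j\to u_x$ locally uniformly in $\mu$-probability. The law of $u^j$ under $\mu_j$ is translation invariant, hence so is its weak limit $\mathbb P$. This proves (2).

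For (3), mollify $B$ at scale $1/j$, multiply by $\zeta(s/j)$, and subtract the value at $0$. The resulting $x^j\in\Omega$ satisfy $\|\ell_{x^j}-\ell_x\|_T\to0$ by the definition of $\Omega$. The functions $r^{-2}x_0^j$ and $r^{-2}x_1^j$ are smooth on $\R^5$. For large $r$ the first is a multiple of $r^{-3}$ and the second vanishes.

Write $f=f_{\rm ref}+rg$, where $f_{\rm ref}$ is a smooth cutoff equal to $n\pi$ for $r\le1$ and to $0$ for $r\ge2$. Near the origin
\[
r^{-2}u=\int_0^g\bigl(1+2r^{-2}\sin^2(ry)\bigr)^{1/2}dy,
\]
so $g$ is a smooth function of $r^2$ and $r^{-2}u$. Thus the data of $g$ lie in $H^k(\R^5)$ for every $k$. Li's theorem \cite{Li} states that radial data for $g$ in $H^k\times H^{k-1}(\R^5)$, with $k\ge4$, give a global solution in that space. (For $n<0$ replace $f$ by $-f$.) Its transform \eqref{u} is a solution in our sense, and Lemma \ref{lem:uniq}(2) gives the convergence.
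\end{proof}

\section{The Hopf argument: variations in an exterior wedge}

Fix $R>0$, on which constants may now depend. In the null coordinates $\xi=r-t$, $\eta=r+t$ we have $L=-4\partial_\xi\partial_\eta+2r^{-2}$. Put
\[
\cW=\{\xi,\eta\ge R\},\qquad \Gamma^+=\cW\cap\{\xi=R\},\qquad \Gamma^-=\cW\cap\{\eta=R\}.
\]
Let $C_\alpha$ be the space of continuous functions on $\cW$ with finite norm $\sup r^{-\alpha}|w|$. Let $\cB\subset C_{3/5}$ be the separable closed subspace on which $r^{-3/5}w\to0$ as $r\to\infty$. Then $\ell_x\in\cB$ for all $x\in\Omega$.

The operator $\cD$ acts on functions on $\cW$. Two other right inverses of $L$ are
\[
\cK g=-\frac14\int_R^\xi\!\int_R^\eta\cR\,g\,d\eta'd\xi',\qquad
\cJ g=-\frac14\int_\xi^\infty\!\int_\eta^\infty\cR\,g\,d\eta'd\xi'.
\]
Note that $\cK g$ vanishes on $\Gamma^\pm$. The next two lemmas are proved in Appendix \ref{app:B}.

\begin{lem}\label{lem:volt}
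The maps $\cD:C_{-11/5}\to C_0$ and $\cK:C_{-9/5}\to C_1$ are bounded. For $\alpha>3$, so are $\cJ:C_{-\alpha}\to C_{2-\alpha}$ and $\nabla\cJ:C_{-\alpha}\to C_{1-\alpha}$. For any $q\in C_{-14/5}$, the operators
\[
I+\cD q\ \text{ on }\cB,\qquad I+\cK q\ \text{ on }C_1,\qquad I+\cJ q\ \text{ on }C_{-1}
\]
have inverses of norm at most $e^{C\|q\|}$, which depend smoothly on $q$.
\end{lem}

\begin{lem}\label{lem:ext}
For every $\ell\in\cB$ the equation $u=\ell-\cD N(u)$ has a unique continuous solution on $\cW$. The maps $\ell\mapsto u-\ell\in C_0$ and $\ell\mapsto q(r,u)\in C_{-14/5}$ are smooth, and are bounded on bounded sets.
\end{lem}

For $\ell=\ell_x$ with $x\in\Omega_0$, this solution is the restriction of $u_x$. From now on $q$ stands for $q(r,u)$. The derivative of $u$ in the direction $h\in\cH$ is
\[
w_h=(I+\cD q)^{-1}\ell_h.
\]
It solves $(L+q)w_h=0$ with data $h$.

Let $\cY$ be the Banach space of pairs $h\in C^1[R,\infty)\times C[R,\infty)$ with $h_0(R)=0$ and $\sup r^{4/5}(|h_0'|+|h_1|)<\infty$. Extension by zero embeds $\cY$ in $\cH$. By \eqref{vel} and its time derivative, on $\cW$,
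\[
\ell_h=\frac{h_0(\xi)+h_0(\eta)}2+\frac12\int_\xi^\eta\Bigl(\cR(t,r;0,r')h_1(r')-\frac t{rr'}h_0(r')\Bigr)dr'.
\]
So $\ell_h\in C_{1/5}$ for $h\in\cY$. Since $w_h-\ell_h\in C_0$, also $w_h\in C_{1/5}$. Now integrate
\[
4\partial_\xi\partial_\eta w_h=(2r^{-2}+q)w_h=O(r^{-9/5})
\]
along characteristics, starting from $t=0$. We find that $w_h\in C^1(\cW)$ and
\begin{equation}\label{wh}
|w_h|\lesssim r^{\frac15}\|h\|_{\cY},\qquad |\partial_\xi w_h|\lesssim\xi^{-\frac45}\|h\|_{\cY},\qquad |\partial_\eta w_h|\lesssim\eta^{-\frac45}\|h\|_{\cY}.
\end{equation}
The linear map $h\mapsto w_h$, into the space defined by these three bounds, depends smoothly on $\ell$.

Since $L(1/r)=0$, the function $w_*=(I+\cJ q)^{-1}(1/r)$ solves $(L+q)w_*=0$. By Lemma \ref{lem:volt},
\begin{equation}\label{wstar}
w_*=r^{-1}+O(r^{-\frac95}),\qquad|\nabla w_*|\lesssim r^{-2}.
\end{equation}
Define
\[
\theta_\ell(h)=\int_R^\infty\bigl(w_*(0,r)h_1(r)-\partial_tw_*(0,r)h_0(r)\bigr)dr.
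\]
This is a smooth map $\cB\to\cY^*$. It never vanishes, by \eqref{wstar}.

\begin{prop}[Splitting]\label{prop:split}
There is a smooth map $\ell\mapsto\Pi_\ell$ from $\cB$ to the bounded operators on $\cY$ with the following property. If $\theta_\ell(h)=0$, then $w_{\Pi_\ell h}=0$ on $\Gamma^-$ and $w_{h-\Pi_\ell h}=0$ on $\Gamma^+$.
\end{prop}

\begin{proof}
For $h\in\cY$, let $y(\xi,\eta)$ be the value of $w_h$ at the point with null coordinates $(R,\eta)$. Then $y=w_h$ on $\Gamma^+$, $y=0$ on $\Gamma^-$, and $Ly=2r^{-2}y$. By \eqref{wh}, $y\in C_{1/5}$ and the Cauchy data of $y$ lie in $\cY$. Put
\[
w=(I+\cK q)^{-1}\bigl(y-\cK(2r^{-2}y)\bigr)\in C_1,\qquad g=2r^{-2}y+qw\in C_{-9/5}.
\]
Then $w=y-\cK g$. Hence $(L+q)w=0$, with $w=w_h$ on $\Gamma^+$ and $w=0$ on $\Gamma^-$.

We compute the Cauchy data of $\cK g$. At the point $(0,r)$ the domain of integration is $\cW\cap\{r'+|t'|\le r\}$, and $d\xi'd\eta'=2\,dt'dr'$. Its two outer sides lie in $r'\ge r/2$ and contribute $O(r^{-4/5})$ to $\nabla\cK g$. In the interior
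\[
\partial_t\cR=\frac{t'}{rr'},\qquad\partial_r\cR=\frac1{2r'}-\frac{r'^2-t'^2}{2r^2r'}.
\]
Using $|g|\lesssim r'^{-9/5}$ and $|t'|\le r'$, we obtain
\[
\partial_t\cK g(0,r)=O(r^{-\frac45}),\qquad \partial_r\cK g(0,r)=-\kappa+O(r^{-\frac45}),\qquad\kappa=\frac14\iint_{\cW}\frac g{r}\,dt\,dr.
\]
So the data of $w$ can be written as $\Pi_\ell h+\kappa(h)(r-R,0)$, with $\Pi_\ell h\in\cY$. Both $\Pi_\ell$ and $\kappa$ are bounded linear maps of $h$ which depend smoothly on $\ell$. If $\kappa(h)=0$, then $w=w_{\Pi_\ell h}$ by uniqueness for the Cauchy problem, and the two vanishing statements hold.

It remains to show that $\ker\kappa=\ker\theta_\ell$. Suppose that $k\in\cY$ and that $w_k=0$ on $\Gamma^+$. The form
\[
(w_*\partial_tw_k-w_k\partial_tw_*)\,dr+(w_*\partial_rw_k-w_k\partial_rw_*)\,dt
\]
is closed. Along $\Gamma^+$ it equals $w_*\,dw_k-w_k\,dw_*=0$. Integrate it around the triangle $0\le t\le r-R$, $r\le\Lambda$. By \eqref{wh} and \eqref{wstar}, the side $r=\Lambda$ contributes $O(\Lambda^{-4/5})$. Hence $\theta_\ell(k)=0$. The same holds if $w_k=0$ on $\Gamma^-$.

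Applying this to $\Pi_\ell h$ and $h-\Pi_\ell h$ gives $\ker\kappa\subset\ker\theta_\ell$. The first space has codimension at most one and the second is proper, so they coincide.
\end{proof}

Let $\cA^\pm$ be the $\sigma$-algebra on $\Omega$ generated by the values of $u_x$ in the cone $\{\pm t\ge r\}$, together with the null sets. These null sets are the same for $\mu$ and $\gamma$, so we may work with $\gamma$.

Let $\cV\subset C_c^\infty(R,\infty)^2$ be a finite dimensional subspace and let $x\in\Omega$. On $\cV$ consider the smooth one-form $\theta^x$ whose value at $h$ is $\theta_{\ell_{x+h}}|_{\cV}$. For a function $F$ on $\Omega$ put $F^x(h)=F(x+h)$.

\begin{prop}\label{prop:hopf}
Let $F$ be a bounded Borel function which is measurable with respect to both $\cA^+$ and $\cA^-$. Then for almost every $x$ we have $dF^x\wedge\theta^x=0$ in distributions on $\cV$.
\end{prop}

\begin{proof}
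Let $\mathcal F^\pm$ be generated by the restriction of $x$ to $(0,R)$ and the values of $u$ on $\Gamma^\pm$. By Lemma \ref{lem:uniq}(3), on $\Omega_0$ these quantities determine $u$ in the cone $\{\pm t\ge r\}$. A Borel set which is a union of fibers of a Borel map between standard Borel spaces is the preimage of a Borel set, by Lusin's separation theorem. Hence $F$ is $\mathcal F^\pm$-measurable up to null sets.

Fix $k_1,k_2\in\cV$ and define
\[
X(\ell)=\theta_\ell(k_2)k_1-\theta_\ell(k_1)k_2,\qquad X^-=\Pi_\ell X,\qquad X^+=X-X^-.
\]
The maps $X^\pm:\cB\to\cY\subset\cH$ are smooth. Since $\theta_\ell(X)=0$, Proposition \ref{prop:split} gives $w_{X^\pm}=0$ on $\Gamma^\pm$.

Cover $\cB$ by countably many open balls $O$ such that $X^\pm$ and their derivatives are bounded on the concentric ball $3O$. Let $\chi$ be a bounded Lipschitz function on $\cB$ which equals $1$ on $O$ and is supported in $2O$. Let $\varphi(x)=\chi(\ell_x)g(x)$, where $g$ is a $C^1_b$ function of finitely many Wiener integrals.

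For a bounded operator $T:\cB\to\cH$, the map $h\mapsto T\ell_h$ on $\cH$ has squared Hilbert--Schmidt norm
\[
\beta\,\E\|T\ell_x\|_{\cH}^2\le C\|T\|^2.
\]
So the vector fields $\varphi X^\pm$ are bounded, and their derivatives along $\cH$ are bounded in Hilbert--Schmidt norm. They therefore belong to the Gaussian Sobolev space $\mathbb D^{1,2}(\cH)$. Such fields have a divergence in $L^2(\gamma)$ \cite[Chapter 5]{Bog}, so that
\begin{equation}\label{ibp}
\E[G\,\delta(\varphi X^\pm)]=\E[\varphi\,\partial_{X^\pm}G],\qquad G\in\mathbb D^{1,2}.
\end{equation}

Let $G$ be a $C_b^1$ function of finitely many pairings of $x$ with test functions on $(0,R)$ and finitely many values of $u$ on $\Gamma^\pm$. Since $|q|\le4r^{-2}$, Gronwall's inequality bounds $w_h$ at any fixed point of $\cW$ by $C\|h\|_{\cH}$, uniformly in $x$. Thus $G\in\mathbb D^{1,2}$. Also $\partial_{X^\pm}G=0$, because $X^\pm$ vanishes on $(0,R)$ and $w_{X^\pm}$ vanishes on $\Gamma^\pm$. These functions $G$ are dense in $L^2(\mathcal F^\pm)$, so \eqref{ibp} gives $\E[F\delta(\varphi X^\pm)]=0$. Adding the two identities, we get
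\[
\E[F\,\delta(\varphi X)]=0.
\]

Write $x=z+h$, where $h\in\cV$ has a Gaussian density $p$ and $z$ is independent of $h$. Since $X$ takes values in $\cV$, we have $\delta(\varphi X)=-p^{-1}\operatorname{div}_h(p\varphi X)$. Take $g=g_1(z)g_2(h)$, with $g_2$ in a countable dense subset of $C_c^\infty(\cV)$. Varying $g_1$ shows that for almost every $z$, and all $g_2$ and $O$,
\[
\int_{\cV}F(z+h)\operatorname{div}_h(p\chi g_2X)\,dh=0.
\]
Hence $X\cdot\nabla F^z=0$ on each open set $\{h:\ell_{z+h}\in O\}$, and so on all of $\cV$. Letting $k_1,k_2$ run through a basis gives $dF^z\wedge\theta^z=0$. This property depends only on the coset $z+\cV=x+\cV$.
\end{proof}

\section{The Hopf argument: non-integrability}

Choose nonnegative bump functions $b_1,b_2,b_3$ of integral one, supported in $(1,2)$, $(2,3)$ and $(K,K+1)$ respectively. The constant $K\ge3$ will be fixed below. Put
\[
k_i^\lambda=\bigl(0,\lambda^{-\frac12}b_i(\cdot/\lambda)\bigr),\qquad\ell^\lambda(t,r)=\lambda^{-\frac12}\ell(\lambda t,\lambda r).
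\]
On $\{r>|t|\}$ define $e_i=\ell_{(0,b_i)}$ and
\[
z_i(t,r)=\int_0^{r-|t|}\cR(t,r;0,r')b_i(r')\,dr'.
\]
Then $|e_i|\le\frac12$ and $0\le z_i\le r$, and $z_i$ is supported in $r-|t|\ge1$. Set
\begin{gather*}
\alpha_i=\int\frac{b_i}r\,dr,\qquad m_{ji}(\ell)=-4\iint\ell\,e_jz_i\,r^{-5}\,dt\,dr,\\
\Xi=\alpha_1(m_{23}-m_{32})+\alpha_2(m_{31}-m_{13})+\alpha_3(m_{12}-m_{21}).
\end{gather*}
The integrals converge absolutely if $\ell=O(r^{3/5})$.

\begin{lem}\label{lem:asym}
As $\lambda\to\infty$, uniformly for $\ell$ in bounded subsets of $\cB$,
\[
(\theta\wedge d\theta)_\ell(k_1^\lambda,k_2^\lambda,k_3^\lambda)=\lambda^{-2}\bigl(\Xi(\ell^\lambda)+O(\lambda^{-\frac12})\bigr).
\]
\end{lem}

\begin{proof}
By \eqref{wstar},
\begin{equation}\label{th1}
\theta_\ell(k_i^\lambda)=\lambda^{-\frac12}\bigl(\alpha_i+O(\lambda^{-\frac45})\bigr).
\end{equation}
We work in the wedge $\cW_\lambda=\{r\ge\lambda+|t|\}$. There the values of $\cD g$ and $\cJ g$ involve only $g|_{\cW_\lambda}$. On this wedge $\cD q$ has norm $O(\lambda^{-4/5})$ on $C_0$, and $\cJ q$ has norm $O(\lambda^{-4/5})$ on $C_{-1}$. Hence $w_j:=w_{k_j^\lambda}$ satisfies
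\[
w_j=\lambda^{\frac12}\bigl(e_j(\cdot/\lambda)+O(\lambda^{-\frac45})\bigr).
\]
By \eqref{far} and $u-\ell=O(1)$, we have $\partial_uq=-8\ell r^{-4}+O(r^{-4})$. Together with \eqref{wstar} this gives
\begin{equation}\label{source}
(\partial_uq)\,w_jw_*=\lambda^{\frac12}\bigl(-8\ell\,e_j(\cdot/\lambda)\,r^{-5}+O(\lambda^{-\frac35}r^{-\frac{22}5})\bigr).
\end{equation}

The derivative $\dot w_*$ of $w_*$ in the direction $k_j^\lambda$ solves
\[
\dot w_*=-\cJ(q\dot w_*)-\cJ\bigl((\partial_uq)w_jw_*\bigr).
\]
The expression \eqref{source} is $O(\lambda^{1/2}r^{-22/5})$, so $\sup_{\cW_\lambda}r|\dot w_*|\lesssim\lambda^{-9/10}$. It follows that $\cJ(q\dot w_*)=O(\lambda^{-27/10})$. The error term in \eqref{source} contributes $O(\lambda^{-5/2})$ to $\dot w_*$. After rescaling we obtain, for $r\ge1$,
\[
\dot w_*(0,\lambda r)=\lambda^{-2}\bigl(8\,\cJ(\ell^\lambda e_jr^{-5})(0,r)+O(\lambda^{-\frac12})\bigr).
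\]
Integrating against $\lambda^{1/2}b_i(r)\,dr$ and using Fubini's theorem gives
\begin{equation}\label{th2}
\partial_{k_j^\lambda}\theta_\ell(k_i^\lambda)=\lambda^{-\frac32}\bigl(m_{ji}(\ell^\lambda)+O(\lambda^{-\frac12})\bigr).
\end{equation}
Since $m_{ji}(\ell^\lambda)=O(\lambda^{1/10})$, the lemma follows from \eqref{th1} and \eqref{th2}.
\end{proof}

\begin{lem}\label{lem:Xi}
If $K$ is large enough, then $\limsup_{\lambda\in\mathbb N,\,\lambda\to\infty}|\Xi(\ell_x^\lambda)|>0$ for almost every $x$.
\end{lem}

\begin{proof}
The function $e_j$ vanishes where $r-|t|$ lies to the right of $\operatorname{supp}b_j$. The function $z_i$ vanishes where $r-|t|$ lies to the left of $\operatorname{supp}b_i$. Hence $m_{ji}=0$ for $j<i$.

Take $\ell=t/r$. On $\{r>1+|t|\}$ this is the free wave with data $(0,r^{-1}\mathbf 1_{r>1})\in\cH$. Since $\cR(t,r;0,r')>0$ for $r>|t|$, the function $e_2$ has the sign of $t$. Thus $m_{21}(\ell)<0$, and this number does not depend on $K$. On the support of $e_3$ we have $r\ge K/2$, so $m_{31}(\ell)$ and $m_{32}(\ell)$ are $O(K^{-2})$. As $\alpha_3\ge1/(K+1)$, we conclude that
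\[
\Xi(\ell)=\alpha_3|m_{21}(\ell)|+O(K^{-2})>0
\]
for large $K$.

So the continuous linear functional $\Xi$ does not vanish on the Cameron--Martin space, and $\Xi(\ell_x)$ is Gaussian with positive variance. By Brownian scaling, $\Xi(\ell_x^\lambda)$ has the same law for every $\lambda$. Fatou's lemma gives
\[
\gamma\Bigl(\limsup_\lambda|\Xi(\ell_x^\lambda)|<\varepsilon\Bigr)\le\gamma\bigl(|\Xi(\ell_x)|<\varepsilon\bigr)\le C\varepsilon
\]
for every $\varepsilon>0$.
\end{proof}

\begin{prop}\label{prop:triv}
The $\sigma$-algebra $\cA^+\cap\cA^-$ is trivial.
\end{prop}

\begin{proof}
Let $F$ be as in Proposition \ref{prop:hopf}. Let $h\in C_c^\infty(0,\infty)^2$, and choose $R>0$ to the left of its support. For integers $\lambda>R$, let $\cV_\lambda$ be spanned by $h,k_1^\lambda,k_2^\lambda,k_3^\lambda$. For almost every $x$ the following three statements hold.
\begin{enumerate}
\item[(a)] For every $\lambda$ we have $dF^x\wedge\theta^x=0$ on $\cV_\lambda$.
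\item[(b)] For every $\lambda$, the points $0$ and $h$ are Lebesgue points of $F^x$ on $\cV_\lambda$.
\item[(c)] For some $\lambda$ we have $\theta^x\wedge d\theta^x\ne0$ at every point of the segment $[0,h]\subset\cV_\lambda$.
\end{enumerate}
Statement (a) is Proposition \ref{prop:hopf}. Statement (b) follows from Fubini's theorem and the Cameron--Martin theorem. For (c), note that $\ell_h$ is bounded, so $\Xi(\ell^\lambda_h)=O(\lambda^{-1/2})$. Now apply Lemmas \ref{lem:asym} and \ref{lem:Xi} to the bounded family $\ell_x+s\ell_h$, $0\le s\le1$.

Fix such $x$ and $\lambda$. Take a connected neighborhood of the segment on which $\theta^x\wedge d\theta^x\ne0$. There $\theta^x\ne0$, so (a) gives $dF^x=c\,\theta^x$ for a distribution $c$. Differentiating (a) gives $dF^x\wedge d\theta^x=0$, that is, $c\,\theta^x\wedge d\theta^x=0$. Hence $c=0$, and $F^x$ is constant almost everywhere in the neighborhood. By (b), $F(x+h)=F(x)$.

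Thus $F$ is invariant under translation by a dense subspace of $\cH$. By the zero-one law for Gaussian measures \cite[Section 2.5]{Bog}, it is almost surely constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
We use the following results of Rokhlin and Sinai \cite{RS}; see also \cite[\S\S11--15]{Ro}. Let $T$ be an automorphism of a Lebesgue probability space. Suppose that $\cA$ is a $\sigma$-algebra with $T^{-1}\cA\subset\cA$, and that the $T^k\cA$, $k\ge0$, generate all measurable sets. Then $\cA$ contains the Pinsker $\sigma$-algebra of $T$, which is also that of $T^{-1}$. If the Pinsker $\sigma$-algebra is trivial, then $T$ is a Kolmogorov automorphism and is mixing of all orders.

Let $t>0$. The cone $\{t'\ge r\}$ contains its forward translates, and its backward translates exhaust space-time. So the hypothesis holds for $(\Phi_t,\cA^+)$, and likewise for $(\Phi_{-t},\cA^-)$. The Pinsker $\sigma$-algebra therefore lies in $\cA^+\cap\cA^-$, which is trivial by Proposition \ref{prop:triv}.

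Mixing along real times follows from mixing along integer times. Indeed, for bounded $F$ the set $\{F\circ\Phi_s:0\le s\le1\}$ is compact in every $L^p(\mu)$ with $p<\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Part (1) is mixing, applied to the density of $\nu$. The law of $x+h$ is absolutely continuous by the Cameron--Martin theorem.

By Birkhoff's theorem, the limit in (2) is $\mu(\sup_I|f-f_*|<\varepsilon)$. It is positive because $\mu$ is equivalent to $\gamma$, and the first components of elements of $\cH$ are dense in $C(I)$.

For (3), regard $x_0$ as an element of the separable Banach space, normed by $\|\cdot\|_\rho$, of continuous functions with $x_0/\rho\to0$ at $0$ and $\infty$. The functional $\cM$ is continuous on this space by \eqref{Nbound}. Apply Schilder's theorem for Gaussian measures and Varadhan's lemma \cite[Section 4.3]{DZ}, whose moment hypothesis is Proposition \ref{prop:Z}. By \eqref{Eid}, the laws of $x_0$ under $\mu_{n,\beta}$ satisfy a large deviation principle with speed $\beta$. The rate is $E-\inf E$, evaluated at $(x_0,0)\in\cH$.

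The sublevel sets of the rate are compact, since \eqref{MN} and Hardy's inequality give $E\ge c\|x\|_{\cH}^2-C$. A minimizer is a static solution of finite energy and degree $n$. By \cite[Theorem 1.1]{Je} there is exactly one such solution, namely $Q_n$. Hence the rate has a positive infimum on the closed set $\{\sup_I|f-Q_n|\ge\varepsilon\}$.
\end{proof}

\appendix

\section{Computations for the potential}\label{app:A}

\begin{proof}[Proof of Lemma \ref{lem:N}]
We have $aa_r=r$, $aa_z=\sin2z$ and
\[
\Psi_{rr}=\int_0^z\frac{2\sin^2y}{a^3}\,dy,\qquad W_v=\Psi_{rr}+\frac{P_z}a.
\]
For $v=\Psi(r,f)$ the chain rule gives
\[
v_{tt}-v_{rr}=a(f_{tt}-f_{rr})+a_z(f_t^2-f_r^2)-2a_rf_r-\Psi_{rr}.
\]
So $a(v_{tt}-v_{rr}+W_v)$ is the left side of \eqref{sk}, which proves \eqref{eq}.

Put $S=r^{-2}\sin^2z$, so that $A=1+2S$ and $a^2=r^2A$. Then $P_{zz}=2+6S-4r^2SA$, and
\[
a^4W_{vv}=2\sin^2z+a^2P_{zz}-P_z\sin2z=2r^2A^2-r^4S(3A^2+1).
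\]
This is \eqref{q}.

Let $r\le1$. Periodicity gives $\Psi(r,z+n\pi)=\Psi(r,z)+v_n(r)$, and hence $W_v(r,v_n+u)=W_v(r,u)+v_n''$. So for $r\le1$, and trivially for $r\ge2$,
\[
M(r,u)=W(r,u)-r^{-2}u^2,\qquad N(r,0)=0.
\]
In these ranges write $u=\Psi(r,z)$. Then $|u|\ge r|z|$ and $|u|\ge\sqrt2\int_0^{|z|}|\sin y|\,dy\ge2^{-1/2}\sin^2z$. Therefore
\[
|q|\le4S\lesssim\min\{r^{-2}|u|,\ r^{-4}u^2\}.
\]
For $1\le r\le2$, both $q$ and $N(r,0)$ are bounded. This gives \eqref{Nbound}. Since $\Psi_{rr}(r,y)$ has the sign of $y$, we have $W\ge0$, which gives \eqref{Mbound}.

Finally $\partial_u=a^{-1}\partial_z$. For $r\ge R$ all $z$-derivatives of $r^2q$ and of $r/a$ are bounded. This gives the first part of \eqref{far}. For $r\ge2$ the function $q$ is even in $u$, with $\partial_u^2q(r,0)=-8r^{-4}$. The second part follows from Taylor's formula.
\end{proof}

To prove \eqref{Eid}, put $\Theta(r,z)=\int_0^za\Psi_r\,dy$. Since $\partial_y\Psi_r=a_r$, we have
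\[
\tfrac12v_r^2+W(r,v)=\tfrac12a^2f_r^2+P(r,f)+\frac d{dr}\Theta(r,f).
\]
For $x\in\cH$ the term $\Theta(r,f)$ vanishes at both ends. Indeed $\Psi_r\to0$ as $r\to0$, and $|\Theta|\lesssim rf^2\le u^2/r\to0$ as $r\to\infty$. Also $v_t=af_t$. Now substitute $v=v_n+u$ and integrate $v_n'u_r$ by parts. This gives \eqref{Eid} with
\[
c_n=\int_0^\infty\Bigl(\tfrac12(v_n')^2+W(r,v_n)\Bigr)dr.
\]
The constant is finite, since $v_n'$ is bounded and $|v_n''|+W(r,v_n)\lesssim1+|\log r|$ on $(0,2]$.

\section{Estimates in the wedge}\label{app:B}

\begin{proof}[Proof of Lemma \ref{lem:volt}]
The section of $\cW$ at radius $r'$ has length at most $2r'$. On the domains of integration of $\cD$, $\cK$ and $\cJ$ we have, respectively,
\[
|\cR|\le1,\qquad|\cR|\le r/r',\qquad|\cR|\le r'/r.
\]
In the last case also $|\nabla_{t,r}\cR|\lesssim r'/r^2$, and the boundary terms in $\nabla\cJ g$ are integrals of $g$ along null rays going out to infinity. The mapping properties follow.

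For the inverses, define in the three cases
\[
m_w(s)=\sup_{r-|t|=s}r^{-\frac35}|w|,\qquad m_w(s)=\sup_{r=s}r^{-1}|w|,\qquad m_w(s)=\sup_{r=s}r|w|.
\]
The kernel bounds give, respectively,
\begin{gather*}
m_{\cD(qw)}(s)\le C\|q\|\int_s^\infty s'^{-\frac65}m_w\,ds',\qquad
m_{\cK(qw)}(s)\le C\|q\|\int_R^ss'^{-\frac95}m_w\,ds',\\
m_{\cJ(qw)}(s)\le C\|q\|\int_s^\infty s'^{-\frac95}m_w\,ds'.
\end{gather*}
The weights are integrable on $[R,\infty)$. So the $k$-th power of each operator has norm at most $(C\|q\|)^k/k!$, and the Neumann series converge.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:ext}]
On $\cW$ the function $N$ is globally Lipschitz in $u$. So there is a unique continuous solution on each triangle $\cW\cap\{r+|t|\le\Lambda\}$, and hence on $\cW$. Let $m(s)$ be the supremum of $r^{-3/5}|u|$ over the part of this triangle where $r-|t|\ge s$.

For $r\ge2$ we have $|N|\lesssim r^{-4}|u|^3$. Hence for $s\ge2$,
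\[
m(s)\le\|\ell\|+Cs^{-\frac45}m(s)^3.
\]
A continuity argument, starting from $s=\Lambda$, gives $m(s)\le2\|\ell\|+1$ for $s\ge s_0$, where $s_0$ depends only on a bound for $\|\ell\|$. For $R\le s\le s_0$ we use $|N|\lesssim r^{-2}(1+|u|)$ and obtain
\[
m(s)\le C(\|\ell\|)+C\int_s^{s_0}m(s')\,ds'.
\]
By Gronwall's inequality, $m(R)$ is bounded independently of $\Lambda$. Thus $u\in C_{3/5}$, and $u-\ell=-\cD N(u)\in C_0$.

By \eqref{Nbound} and \eqref{far}, for $u$ in a bounded subset of $C_{3/5}$,
\[
|\partial_u^kN(r,u)|\le C_k\,r^{-\frac{11}5-\frac{3k}5},\qquad k\ge0.
\]
So the maps $u\mapsto N(r,u)\in C_{-11/5}$ and $u\mapsto q(r,u)\in C_{-14/5}$ are smooth. The map $u\mapsto u+\cD N(u)$ is then a smooth bijection of $\cB$. Its derivative $I+\cD q$ is invertible by Lemma \ref{lem:volt}, so its inverse is smooth.
\end{proof}

\end{document}
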